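\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[text={6.6in,9.1in},centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Cantor spectrum on Cayley graphs]{Cantor spectrum and differentially transcendental cogrowth on Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cayley graph, spectral decimation, Julia set, Kesten measure, cogrowth.}
\subjclass[2020]{47A10, 05C50, 20F65, 37F10}

\begin{document}

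\begin{abstract}
We construct a Cayley graph of a solvable group, with invariant integer edge weights of both signs, whose spectrum is a Cantor set. We also construct unweighted Cayley graphs, of solvable groups and of finitely presented groups, whose spectrum is the disjoint union of a Cantor set and finitely many intervals. The Cantor set carries all but an arbitrarily small part of the Kesten measure, and the measure is singular continuous there. For solvable groups an interval is unavoidable. The cogrowth series of these graphs satisfy no algebraic differential equation. The proofs apply spectral decimation to the orbits of a reversible Turing machine.
\end{abstract}

\maketitle

\section{Introduction}

Cantor spectrum has been found on many self-similar graphs, among them Schreier graphs of groups acting on rooted trees; see for example \cite{BG,CT,GLN,GNP}. In this paper we look for it on Cayley graphs. Whether it can occur there is an open question, recorded by Grigorchuk, Nagnibeda and P\'erez \cite{GNP}. The shapes listed in \cite{GNP} are finite unions of intervals and points, with one exception: Grigorchuk and Simanek \cite{GS} found a weighted Cayley graph of the lamplighter group whose spectrum is an interval together with a convergent sequence. Singular continuous spectral measures also occur on that group \cite{GV}; see \cite{Bor} for a recent account. We know of no earlier Cayley graph, weighted or not, whose spectrum has been shown to have uncountably many components.

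We answer the question affirmatively when weights of both signs are allowed. For the simple random walk we obtain Cantor spectrum apart from finitely many intervals of arbitrarily small spectral mass. We do not remove these intervals, so it remains open whether the \emph{whole} spectrum of a simple random walk can be a Cantor set. On a solvable group it cannot (Remark~\ref{rem:interval}).

The same graphs solve a problem in enumerative combinatorics. Cogrowth series need not satisfy a linear differential equation with polynomial coefficients \cite{GP,BM}. Pak \cite{Pak} asked for an explicit group and generating set whose cogrowth series satisfies no algebraic differential equation; see also \cite{PS}. Cardinality arguments do not provide an explicit or a finitely presented example. Ours is both.

The main tool is spectral decimation for the $pq$-model of Chen and Teplyaev \cite{CT}, in which eliminating two sites out of every three reproduces the operator at a new energy. The coefficients of that model are aperiodic, whereas a Cayley graph looks the same from every vertex. To pass from one to the other we take the Fourier transform over an abelian normal subgroup, which turns convolution operators into operators over a shift space \cite{DS,Aus}. Grabowski \cite{Gra} used this to run Turing machines in group rings and to compute atoms of spectral measures. We use a machine which produces the coefficients of the $pq$-model from \emph{every} initial tape. It is a first-return map of the SMART machine of Cassaigne, Ollinger and Torres-Avil\'es \cite{COT}; see also \cite{CS}.

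\section{Main Results}

Let $G$ be a group and let $S=S^{-1}$ be a finite generating set with $1\notin S$. The group ring $\C[G]$ acts on $\ell^2(G)$ by convolution, and $\tau(T)$ denotes the coefficient of $1$ in $T$. For a finite set $Y\subset G$ we write $[Y]=\sum_{y\in Y}y$. Thus $[S]$ is the adjacency operator of the Cayley graph; the Markov operator and the Laplacian are affine functions of it. The \emph{Kesten measure} of a self-adjoint $T\in\C[G]$ is the probability measure $\mu_T$ with moments $\tau(T^n)$. Its support is the spectrum $\sigma(T)$.

Fix an integer $r\ge2$, and put
\begin{equation}\label{eq:R}
\kappa=6^r,\qquad \theta=(1-2^{-r})(1-3^{-r}),\qquad c=\kappa^2+1+\kappa^{-2},\qquad R(z)=z^3-cz.
\end{equation}
Note that $\theta\to1$ as $r\to\infty$. The polynomial $R$ is affinely conjugate to the decimation polynomial of \cite{CT} with $p/q=\kappa^2$. Its Julia set $\J$ is a Cantor set of Lebesgue measure zero. It lies in $[-b,b]$, where $b=\kappa+\kappa^{-1}$, and contains the repelling fixed point $0$. Let $\nu$ be the balanced measure of $R$ \cite{Bro}. This is a probability measure without atoms, with support $\J$, such that
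\begin{equation}\label{eq:balanced}
\int f\,d\nu=\int\frac13\sum_{R(x)=y}f(x)\,d\nu(y)\qquad\text{for all }f\in C(\J).
\end{equation}
In particular $\nu$ is singular continuous. We write $\nu_t$ for its image under $x\mapsto tx$.

\begin{theorem}\label{thm:weighted}
There are a solvable group $G$, a finite symmetric generating set $S$, and integer weights $w(s)=w(s^{-1})$ such that the spectrum of $T=\sum_{s\in S}w(s)s$ is the Cantor set $\kappa^5\J$. Moreover $\mu_T=\theta\nu_{\kappa^5}+(1-\theta)\delta_0$.
\end{theorem}

\begin{theorem}\label{thm:simple}
There are a group $G$ and a finite symmetric generating set $S$ such that
\[
\sigma([S])=\kappa^4\J\ \sqcup\ I_1\sqcup\dots\sqcup I_k,
\]
where the $I_j$ are compact intervals. The restriction of $\mu_{[S]}$ to $\kappa^4\J$ is $\theta\nu_{\kappa^4}$. The group can be chosen solvable. It can also be chosen finitely presented and elementary amenable.
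\end{theorem}

The \emph{cogrowth series} of $(G,S)$ is $C(t)=\sum_{n\ge0}\tau([S]^n)t^n$. It counts the words in $S$ that represent the identity.

\begin{theorem}\label{thm:cogrowth}
For the pairs $(G,S)$ constructed in the proof of Theorem~\ref{thm:simple}, the functions $t,C,C',C'',\dots$ are algebraically independent over $\C$.
\end{theorem}

\begin{remark}\label{rem:interval}
Suppose that $G$ is amenable and that a subgroup of finite index has a homomorphism $\varphi$ onto $\Z$. This holds for every infinite finitely generated solvable group, and for both groups in Theorem~\ref{thm:simple}. Then $\sigma([S])$ contains an interval, whatever the generating set.

Indeed, induce the character $e^{it\varphi}$ to $G$. The largest eigenvalue of $[S]$ in this finite-dimensional representation depends continuously on $t$, and it lies in $\sigma([S])$ by amenability. It equals $|S|$ at $t=0$. It is smaller at $t=\pi$, where there is no invariant vector. The same argument applies to any positive weights, so negative weights are necessary in Theorem~\ref{thm:weighted}.
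\end{remark}

\section{Proof of Theorems \ref{thm:weighted} and \ref{thm:simple}}

We write $\Z_n$ for the cyclic group of order $n$.

\subsection{A self-similar machine}

A configuration consists of a left stack, a state, and a right stack:
\[
\Omega=\{0,1,2\}^{\N}\times\{F_1,F_2,E_1,E_2\}\times\{0,1,2\}^{\N}.
\]
Each stack is written with its top symbol first. Let $\PP$ be the uniform product measure on $\Omega$. In what follows $\alpha,\beta$ are arbitrary stacks and $s,x\in\{1,2\}$. Define $U:\Omega\to\Omega$ by six rules:
\begin{equation}\label{eq:rules}
\begin{aligned}
&\text{(a)}\ \ (\alpha,F_s,0\beta)\mapsto(\beta,F_1,s\alpha),&\qquad
&\text{(b)}\ \ (\alpha,F_s,x\beta)\mapsto(\alpha,E_s,x\beta),\\
&\text{(c)}\ \ (0\alpha,E_1,\beta)\mapsto(\alpha,F_1,0\beta),&
&\text{(d)}\ \ (x\alpha,E_1,\beta)\mapsto(x\alpha,F_2,\beta),\\
&\text{(e)}\ \ (\alpha,E_2,x\beta)\mapsto(\beta,E_x,0\alpha),&
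&\text{(f)}\ \ (\alpha,E_2,0\beta)\mapsto(0\alpha,F_2,\beta).
\end{aligned}
\end{equation}
As $s$ and $x$ vary, the left sides partition $\Omega$ into twelve cylinders of equal measure, and so do the right sides. Hence $U$ is a homeomorphism preserving $\PP$.

The \emph{type} $\eta(\xi)$ of a configuration $\xi$ is $1$ if its state is $E_1$ or $E_2$, and $0$ otherwise. The role of dilation by $3$ is played by the injection
\[
\rho(\alpha,F_s,\beta)=(\beta,F_1,s\alpha),\qquad \rho(\alpha,E_s,\beta)=(\beta,E_2,s\alpha).
\]
Its image $\Omega_0$ consists of the configurations with state $F_1$ or $E_2$ and a nonzero symbol on top of the right stack. The image of $\PP$ under $\rho$ is $3\PP|_{\Omega_0}$.

\begin{proposition}[Self-similarity of $U$]\label{prop:machine}
We have $\Omega=\Omega_0\sqcup U\Omega_0\sqcup U^2\Omega_0$ and $U^3\rho=\rho U$. For every $\xi\in\Omega$,
\[
\eta(\rho\xi)=\eta(\xi),\qquad \eta(U\rho\xi)=1,\qquad \eta(U^2\rho\xi)=0.
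\]
\end{proposition}

This is a finite verification, carried out in Appendix~\ref{app}.

\begin{corollary}\label{cor:aperiodic}
$U$ has no periodic points.
\end{corollary}

\begin{proof}
Otherwise let $n\ge1$ be the least period that occurs. Since $U$ permutes the three sets $U^j\Omega_0$ cyclically, $3$ divides $n$, and an orbit of period $n$ contains a point $\rho\xi$. Then $U^{n/3}\xi=\xi$, a contradiction.
\end{proof}

\subsection{Spectral decimation along the orbits}

Put $a(\xi)=\kappa^{\eta(\xi)-\eta(U\xi)}$. Let $H_\xi$ be the Jacobi matrix on $\ell^2(\Z)$ with zero diagonal and
\[
H_\xi(n,n+1)=H_\xi(n+1,n)=a(U^n\xi).
\]
Up to a scalar factor, this is a symmetrized two-sided $pq$ walk. The Schur complement computed below is the one in \cite{CT}, written in symmetric form.

\begin{proposition}[Spectral decimation]\label{prop:decimation}
For every $n\ge0$,
\[
\int_\Omega H_\xi^n(0,0)\,d\PP(\xi)=\int x^n\,d\nu(x).
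\]
The function $g(z)=\int(z-x)^{-1}d\nu(x)$ satisfies
\begin{equation}\label{eq:g}
g(z)=\tfrac13R'(z)\,g(R(z)),\qquad z\in\C\setminus\J.
\end{equation}
\end{proposition}

\begin{proof}
Equation \eqref{eq:g} is classical: apply \eqref{eq:balanced} to $f(x)=(z-x)^{-1}$. We show that, for large $|z|$, it is also satisfied by
\[
\tilde g(z)=\int(z-H_\xi)^{-1}(0,0)\,d\PP(\xi).
\]

Let $\eta_n=\eta(U^n\xi)$. By Proposition~\ref{prop:machine}, the three edges of $H_{\rho\xi}$ between the sites $3n$ and $3n+3$ have weights
\[
\kappa^{\eta_n-1},\qquad \kappa,\qquad \kappa^{-\eta_{n+1}}.
\]
With respect to $\ell^2(3\Z)\oplus\ell^2(\Z\setminus3\Z)$, write
\[
z-H_{\rho\xi}=\begin{pmatrix}z&-M\\-M^*&Q\end{pmatrix},\qquad
Q^{-1}=\bigoplus_{n\in\Z}\frac1{z^2-\kappa^2}\begin{pmatrix}z&\kappa\\ \kappa&z\end{pmatrix}.
\]
The squares of the two weights at the site $3n$ add up to $\kappa^{2\eta_n-2}+\kappa^{-2\eta_n}=1+\kappa^{-2}$, for either value of $\eta_n$. The product of the three weights between $3n$ and $3n+3$ is $a(U^n\xi)$. Identifying $3\Z$ with $\Z$, we find that the Schur complement is
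\begin{equation}\label{eq:schur}
\Sigma(z)=z-MQ^{-1}M^*=\frac{R(z)-H_\xi}{z^2-\kappa^2}.
\end{equation}

For these families of operators, let $\Tr$ denote the $\PP$-average of the sum of the diagonal entries at those of the sites $0,1,2$ on which the operator acts. Replacing $\xi$ by $U\xi$ translates each operator by three sites, and $U$ preserves $\PP$. Hence $\Tr$ is cyclic. By Proposition~\ref{prop:machine}, $\Tr(z-H_{\rho\xi})^{-1}=3\tilde g(z)$. The block inversion formula and the identity $\Sigma'=1+MQ^{-2}M^*$ now give
\begin{align*}
3\tilde g(z)&=\Tr\Sigma^{-1}+\Tr\big(Q^{-1}+Q^{-1}M^*\Sigma^{-1}MQ^{-1}\big)
=\Tr Q^{-1}+\Tr(\Sigma^{-1}\Sigma')\\
&=\frac{2z}{z^2-\kappa^2}+R'(z)\tilde g(R(z))-\frac{2z}{z^2-\kappa^2}.
\end{align*}
Thus $\tilde g$ satisfies \eqref{eq:g} near infinity.

Finally, $g-\tilde g=O(z^{-2})$. If $g-\tilde g=O(z^{-j})$ with $j\ge2$, then \eqref{eq:g} improves this to $O(z^{2-3j})$. So $g=\tilde g$ near infinity, and the moments agree.
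\end{proof}

\subsection{The group}\label{sec:group}

We make one of two choices of a set $I$ of cells and a group $\Lambda$ of permutations of $I$. In both, $\Lambda$ fixes a distinguished cell $*$.
\begin{enumerate}
\item[(A)] $I=\{*\}\sqcup\Z$, and $\Lambda$ is the group $D_\infty$ of maps $i\mapsto\pm i+n$.
\item[(B)] $I=\{*\}\sqcup\Z\sqcup\N$, where we view $\Z\sqcup\N$ as three rays. Houghton's group $\mathsf H_3$ consists of the permutations of $\Z\sqcup\N$ that are eventually a translation on each ray. We let $\Lambda$ be generated by $\mathsf H_3$ and $D_\infty$, the latter fixing $\N$ pointwise. Then $[\Lambda:\mathsf H_3]=2$.
\end{enumerate}

Let $K$ be the ring $\mathbb F_{2^r}\times\mathbb F_{3^r}$, so that $|K|=\kappa$. The restricted wreath product $\Gamma=K\wr_I\Lambda$ acts on the compact group $X=K^I$ by permutations of the cells and by finitely supported translations. Let $\mathcal A$ be the additive group of affine functions
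\[
f:X\to K,\qquad f(x)=y+\sum_{i\in I}y_ix_i,
\]
where $y,y_i\in K$ and only finitely many $y_i$ are nonzero. We set
\[
G_0=\mathcal A\rtimes\Gamma,\qquad \gamma f\gamma^{-1}=f\circ\gamma^{-1}.
\]
The constant functions form a finite central subgroup $Z=Z'\times Z''$, with $Z'=\mathbb F_{2^r}$ and $Z''=\mathbb F_{3^r}$. The quotient is $G_0/Z=K^2\wr_I\Lambda$.

In case (A), $G_0$ is finitely generated and solvable. In case (B) it is elementary amenable, since $\mathsf H_3$ is (locally finite)-by-$\Z^2$. It is also finitely presented, for the following reason. By \cite[Theorem 1.1]{Cor}, a permutational wreath product with finite lamp group is finitely presented if the acting group is finitely presented, has finitely generated point stabilizers, and has finitely many orbits on pairs. The group $\mathsf H_3$ is finitely presented \cite{Brown}, its point stabilizers are isomorphic to $\mathsf H_3$, and it is $2$-transitive on $I\setminus\{*\}$. Hence $K^2\wr_I\mathsf H_3$ is finitely presented, and so are $G_0/Z$ and $G_0$.

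Next we place the machine in $X$. Split the additive group of $K$ in two ways, as $\Z_3\oplus K'$ and as $\Z_2^2\oplus K''$. Store the state in the $\Z_2^2$-component of the cell $*$. Store the right stack in the $\Z_3$-components of the cells $0,1,2,\dots$ of $\Z$, and the left stack in those of $-1,-2,\dots$. This gives a splitting $X=\Omega\times Y$ preserved by $D_\infty$.

On each of the twelve cylinders in \eqref{eq:rules}, $U$ is an element of $D_\infty$ followed by a finitely supported translation in $\Omega$. The element of $D_\infty$ is $i\mapsto-i$ for (a) and (e), a shift for (c) and (f), and the identity for (b) and (d). Letting the same elements of $\Gamma$ act on $X$, we obtain a skew product $\tilde U:X\to X$ over $U$. It is a bijection, and it has no periodic points by Corollary~\ref{cor:aperiodic}.

Let $W=\{*,-1,0\}$. For $v\in K^W$ put $X_v=\{x\in X:x|_W=v\}$. On $X_v$, the map $\tilde U$ agrees with one of the elements of $\Gamma$ just described, which we call $\gamma_v$. The function $a$, lifted to $X$, is constant on $X_v$, and we write its value as $\kappa^{j(v)-1}$ with $j(v)\in\{0,1,2\}$.

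The generators will lie in $G_0\times B\times\Z$, where $B$ is the finite abelian group
\[
B=K^4\times\Z_{2\kappa^3+1}\times\Z_2\times(\Z_4^2)^{m}\times(\Z_4^2)^2.
\]
The integer $m$ is chosen in Section~\ref{sec:main}; for now only the first two factors are used. Number the elements $v\in K^W$ by $t_v\in\{1,\dots,\kappa^3\}\subset\Z_{2\kappa^3+1}$, and define
\begin{align*}
\mathcal A_v&=\Big\{x\mapsto\sum_{i\in W}y_i(x_i-v_i)\ :\ (y_i)\in K^W\Big\}\subset\mathcal A,\\
\Theta_j&=\big\{(k_1k_2+k_3k_4,\ k)\ :\ k\in K^4,\ k_i=0\text{ for }i>2j\big\}\subset Z\times K^4,\\
S_v&=\gamma_v\,\mathcal A_v\,\Theta_{j(v)}\,t_v,\qquad\qquad S_0=\bigcup_v\,(S_v\cup S_v^{-1}).
\end{align*}
The factor $\mathcal A_v$ will read the tape, $\gamma_v$ will perform the step, and $\Theta_{j(v)}$ will supply its weight. An element of $S_v$ determines its factors, so $[S_v]=\gamma_v[\mathcal A_v][\Theta_{j(v)}]t_v$. The labels $\pm t_v$ make all the sets $S_v$ and $S_v^{-1}$ pairwise disjoint, and none of them contains $1$.

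The subgroup $\Phi=Z\times B$ is finite and central. For a character $\omega$ of $\Phi$, let
\[
e_\omega=\frac1{|\Phi|}\sum_{h\in\Phi}\overline{\omega(h)}\,h
\]
be the corresponding central projection. Call $\omega$ \emph{regular} if it is nontrivial on both $Z'$ and $Z''$. The proportion of regular characters is $\theta$.

\begin{proposition}\label{prop:regular}
If $\omega$ is regular, then $\tau(e_\omega[S_0]^n)=|\Phi|^{-1}\int x^n\,d\nu_{\kappa^4}(x)$ for all $n\ge0$.
\end{proposition}

\begin{proof}
Let $\psi$ be the restriction of $\omega$ to $Z=K$. It is nontrivial on each of the two fields, so
\begin{equation}\label{eq:orth}
\sum_{y\in K}\psi(yx)=\begin{cases}\kappa,&x=0,\\0,&x\ne0.\end{cases}
\end{equation}
In particular, every additive character of $K$ has the form $y\mapsto\psi(yx)$.

Let $\mathcal C$ be the algebraic crossed product of $C(X)$ by $\Gamma$. Its elements are finite sums $\sum\gamma u_\gamma$ with $u_\gamma\in C(X)$, and we put $\tau_X(\sum\gamma u_\gamma)=\int_Xu_1$, using the Haar probability measure. Define a $*$-homomorphism $\pi:\C[G_0\times B]\to\mathcal C$ by
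\[
\pi(f)=\psi\circ f\quad(f\in\mathcal A),\qquad \pi(\gamma)=\gamma\quad(\gamma\in\Gamma),\qquad \pi(h)=\omega(h)\quad(h\in B).
\]
By \eqref{eq:orth}, $\int\psi\circ f=0$ unless $f$ is constant. So $\tau_X\circ\pi$ equals $\omega$ on $\Phi$ and vanishes on all other group elements. That is,
\begin{equation}\label{eq:traces}
\tau(e_\omega T)=|\Phi|^{-1}\tau_X(\pi(T))\qquad\text{for all }T\in\C[G_0\times B].
\end{equation}

Again by \eqref{eq:orth}, $\pi([\mathcal A_v])=\kappa^3\mathbf 1_{X_v}$, and for $x_1,x_2\in K$,
\[
\sum_{k_1,k_2\in K}\psi(k_1k_2+x_1k_1+x_2k_2)=\kappa\,\psi(-x_1x_2).
\]
Hence $\pi([\Theta_j])$ is a scalar of modulus $\kappa^j$. It follows that
\[
\pi([S_0])=\kappa^4(\mathbf u\,a+a\,\mathbf u^*),\qquad \mathbf u=\sum_v\zeta_v\,\gamma_v\mathbf 1_{X_v},
\]
for certain scalars $\zeta_v$ of modulus one.

The sets $\gamma_vX_v$ partition $X$. Therefore $\mathbf u$ is unitary and $\mathbf u^*a\,\mathbf u=a\circ\tilde U$, and likewise for every function in $C(X)$. For $l\neq0$, the coefficient of $\gamma$ in $\mathbf u^l$ is supported where $\tilde U^lx=\gamma x$. Since $\tilde U$ has no periodic points, the coefficient of $1$ vanishes.

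Now expand $(\mathbf ua+a\mathbf u^*)^n$ as a sum over the nearest neighbor walks of length $n$ on $\Z$ starting at $0$. Only the closed walks contribute to $\tau_X$. Each contributes the integral of the product of the functions $a\circ U^i$ over the edges $\{i,i+1\}$ that it traverses, counted with multiplicity. The total is $\int H_\xi^n(0,0)\,d\PP(\xi)$. Proposition~\ref{prop:decimation} and \eqref{eq:traces} finish the proof.
\end{proof}

\subsection{The main proof}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Take choice (A) and any $m$. The sum of $e_\omega$ over the regular characters is
\[
e=(1-2^{-r}[Z'])(1-3^{-r}[Z'']).
\]
So $T=\kappa e[S_0]$ is self-adjoint and has integer coefficients. It vanishes on the range of $1-e$. By Proposition~\ref{prop:regular}, $\mu_T=\theta\nu_{\kappa^5}+(1-\theta)\delta_0$. As $0\in\J$, the support of this measure is $\kappa^5\J$. Let $S$ be the support of $T$, which does not contain $1$, and let $G$ be the group it generates. Passing to this subgroup does not change the moments of $T$.
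\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
We add generators that act as zero for the regular characters and move the rest of the spectrum away from $\kappa^4\J$.

Fix a finite symmetric generating set of $G_0/Z$ that does not contain the identity, and let $S_1\subset G_0$ be its full preimage. Then $S_1$ generates $G_0$. It is a union of cosets of $Z$, so $e_\omega[S_1]=0$ for regular $\omega$. The number $N=|S_0|+|S_1|$ does not depend on $m$. Let $m$ be the least integer with $2^m>N$.

Let $D\subset\Z_4^2$ consist of the six elements with exactly one nonzero coordinate. The sum of a character over $D$ is $6$, $2$ or $-2$. Define
\begin{gather*}
O=(Z'\times\{0\})\cup(Z''\times\{1\})\subset Z\times\Z_2,\\
L=(D^2\times\{0\})\cup(\{0\}\times\{\pm1\})\subset(\Z_4^2)^2\times\Z,\\
S_2=O\times D^m\times L,
\end{gather*}
where the powers of $D$ are Cartesian. The sets $S_0,S_1,S_2$ are symmetric and pairwise disjoint, and they do not contain $1$.

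Let $S=S_0\cup S_1\cup S_2$ and $G=\langle S\rangle$. This group contains $G_0$ and projects onto the factor $\Z$, so it has finite index in $G_0\times B\times\Z$. It is therefore solvable in case (A), and finitely presented and elementary amenable in case (B). The Kesten measure may be computed in the larger group.

The sum of a character $\omega$ over $O$ is zero if $\omega$ is regular. Otherwise it is $2^r$, $\pm3^r$ or $2^r\pm3^r$, hence a nonzero integer. Let $A_{\Z}$ be the adjacency operator of $\Z$. On $e_\omega\ell^2(G_0\times B)\otimes\ell^2(\Z)$ we obtain
\[
[S]=([S_0]+[S_1])\otimes1+1\otimes n_\omega(d_\omega+A_{\Z}),
\]
with integers $n_\omega$ and $d_\omega$. Here $|d_\omega|\ge4$, while $n_\omega=0$ if $\omega$ is regular and $|n_\omega|\ge2^m>N$ if it is not.

By Proposition~\ref{prop:regular}, the regular characters together contribute $\theta\nu_{\kappa^4}$ to the Kesten measure. The support of this contribution lies in $[-N,N]$.

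For any other $\omega$, the spectrum of $[S]$ on the corresponding subspace is the Minkowski sum of a nonempty compact subset of $[-N,N]$ and the interval $n_\omega[d_\omega-2,d_\omega+2]$. This interval has length greater than $4N$ and distance greater than $2N$ from $0$. So the sum is a compact interval disjoint from $[-N,N]$. There are finitely many characters $\omega$, and the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:cogrowth}}

The function $g$ is the logarithmic derivative of the B\"ottcher coordinate of $R$. It is differentially transcendental over $\C(z)$ by a theorem of Becker and Bergweiler \cite{BB}; see \cite{DFM} for related results on self-similar graphs. The intervals in Theorem~\ref{thm:simple} add a term to $g$ that we have not computed, so we need to allow arbitrary analytic coefficients. The argument is in the tradition of Ritt \cite{Ritt}.

Let $V=\{|z|<2b\}$, and let $\mathcal M$ be the field of meromorphic functions on $V$. The set $V\setminus\J$ is connected.

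\begin{proposition}\label{prop:hyper}
The functions $g,g',g'',\dots$ on $V\setminus\J$ are algebraically independent over $\mathcal M$.
\end{proposition}

\begin{proof}
Since $\kappa\ge36$, the critical values $\pm2(c/3)^{3/2}$ of $R$ lie outside $\overline V$. Also $|R(z)|>|z|$ for $|z|\ge2b$. So $R$ has three univalent inverse branches $\phi_1,\phi_2,\phi_3:V\to V$, with disjoint, relatively compact images. Call a nonempty composition $\phi$ of these a \emph{branch}. Each branch has an attracting fixed point, which lies in $\phi(\J)$. It also has a univalent Koenigs coordinate $w_\phi:V\to\C$, with $w_\phi\circ\phi=\lambda w_\phi$ for some $0<|\lambda|<1$.

Suppose the proposition is false. Then $\mathcal M(g,g',\dots)$ has finite transcendence degree over $\mathcal M$, so $u=g'/g$ satisfies an algebraic differential equation over $\mathcal M$. We will deduce that all three $\phi_i$ are M\"obius maps in a common coordinate, and then show that this is impossible.

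\smallskip
\emph{Step 1: an invariant equation.}
Consider polynomials $P$ in variables $u_1,u_2,\dots$ with meromorphic coefficients. Write $P[u]$ for the result of substituting $u^{(j-1)}$ for $u_j$. Give $u_j$ weight $j$, and order the monomials by weight, breaking ties in a fixed way. Among the nonzero $P$ over $\mathcal M$ with $P[u]=0$, choose one whose largest monomial is least. Normalize the coefficient of that monomial to be $1$, and let $k\ge1$ be its weight.

For locally univalent $f$ put $\mathcal Nf=f''/f'$, so that $\mathcal N(f\circ h)=(\mathcal Nf\circ h)h'+\mathcal Nh$. For a univalent map $h$ and a polynomial $\tilde P$ of weight at most $k$, define $h^\#\tilde P$ by requiring
\begin{equation}\label{eq:pullback}
(h^\#\tilde P)[\mathcal N(f\circ h)]=(h')^k\cdot\big(\tilde P[\mathcal Nf]\circ h\big)\qquad\text{for all }f.
\end{equation}
Explicitly, one composes the coefficients with $h$, replaces $u_j$ by
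\[
\Big(\frac1{h'}\frac d{dz}\Big)^{j-1}\frac{u_1-\mathcal Nh}{h'}=(h')^{-j}u_j+(\text{terms of lower weight}),
\]
and multiplies by $(h')^k$. Thus the coefficients of weight $k$ are simply composed with $h$. Also $(h_1\circ h_2)^\#=h_2^\#h_1^\#$.

Let $\phi$ be a branch and let $f$ be a local primitive of $g$, so that $\mathcal Nf=u$. By \eqref{eq:g}, $(f\circ\phi)'$ is a constant multiple of $g$, and hence $\mathcal N(f\circ\phi)=u$. Therefore $(\phi^\#P)[u]=0$. The largest monomial cancels in $\phi^\#P-P$, so minimality gives $\phi^\#P=P$.

\smallskip
\emph{Step 2: the equation in Koenigs coordinates.}
Call $\phi$ \emph{good} if $\phi(\J)$ contains no pole of a coefficient of $P$. There are finitely many such poles in $\J$, and the $3^n$ branches of length $n$ have disjoint images. So good branches exist. If $\phi$ is good, then so is each $\phi\circ\phi_i$.

For good $\phi$, write $P=w_\phi^\#P_\phi$. The coefficients of $P_\phi$ are holomorphic at $0$. By Step~1, $P_\phi$ is invariant under the map $w\mapsto\lambda w$. So the coefficient $A$ of a monomial of weight $j\le k$ satisfies
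\[
A(w)=\lambda^{k-j}A(\lambda w).
\]
Iterating, we see that $A=0$ if $j<k$ and that $A$ is constant if $j=k$. Thus $P_\phi$ is the weight $k$ part $P_0$ of $P$. It has constant coefficients and does not depend on $\phi$. Consequently, for any two good branches,
\begin{equation}\label{eq:transition}
h^\#P_0=P_0,\qquad\text{where }h=w_\phi\circ w_{\tilde\phi}^{-1}.
\end{equation}

\smallskip
\emph{Step 3: the map $h$ is M\"obius.}
Let $\mathcal U$ be the unipotent group of series $t+a_2t^2+\cdots$ modulo $t^{k+3}$, under composition. It has automorphisms $(\delta_\lambda p)(t)=p(\lambda t)/\lambda$. Define the normalized jet $j_zf\in\mathcal U$ by
\[
(j_zf)(t)=\frac{f(z+t)-f(z)}{f'(z)}.
\]
Then $P_0[\mathcal Nf](z)=\hat P(j_zf)$ for a nonconstant polynomial function $\hat P$ on $\mathcal U$ with $\hat P\circ\delta_\lambda=\lambda^k\hat P$. The chain rule reads
\[
j_z(f\circ h)=(\delta_{h'(z)}\,j_{h(z)}f)\circ j_zh.
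\]
By \eqref{eq:pullback} and \eqref{eq:transition}, every jet $j_zh$ therefore belongs to
\[
\mathcal U_0=\{p_0\in\mathcal U:\ \hat P(p\circ p_0)=\hat P(p)\text{ for all }p\in\mathcal U\}.
\]

This is a proper algebraic subgroup of $\mathcal U$. It is connected because it is unipotent, and it is preserved by all $\delta_\lambda$. Its Lie algebra is thus spanned by some of the vector fields $L_i=t^{i+1}\partial_t$. Since $[L_i,L_j]=(j-i)L_{i+j}$, the fields $L_1$ and $L_2$ generate the Lie algebra of $\mathcal U$, so one of them is missing.

Let $\mathcal S$ denote the Schwarzian derivative. The maps $p\mapsto p''(0)$ and $p\mapsto\mathcal Sp(0)$ are homomorphisms from $\mathcal U$ to $(\C,+)$. Their differentials vanish on every $L_i$ except $L_1$ and $L_2$, respectively. So one of these maps vanishes on $\mathcal U_0$. This gives $h''\equiv0$ or $\mathcal Sh\equiv0$, and in both cases $h$ is M\"obius.

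\smallskip
\emph{Step 4: contradiction.}
Fix a good $\phi$, and put $w=w_\phi$ and $w_i=w_{\phi\circ\phi_i}$. The function $q=\mathcal Sw$ is holomorphic on $V$. By Step~3 and the Koenigs equations,
\[
\mathcal S(w\circ\phi_i)=\mathcal S(w\circ\phi\circ\phi_i)=\mathcal S(w_i\circ\phi\circ\phi_i)=\mathcal Sw_i=q.
\]
On $\phi_i(V)$ we have $w=(w\circ\phi_i)\circ R$, and so $q=(q\circ R)(R')^2+\mathcal SR$ there. Hence the function
\[
\Psi=\frac{q-\mathcal SR}{(R')^2}\in\mathcal M
\]
satisfies $\Psi\circ\phi_1=\Psi\circ\phi_2=\Psi\circ\phi_3$. Since $\mathcal SR$ has a double pole at each critical point, the poles of $\Psi$ are exactly $\pm\sqrt{c/3}$.

Continue the $\phi_i$ along the real segment from $0$ to the critical value $2(c/3)^{3/2}$. Their values stay in $[-2\sqrt{c/3},2\sqrt{c/3}]\subset V$, so the identity persists. Two of them tend to the pole $-\sqrt{c/3}$. The third tends to $2\sqrt{c/3}$, where $\Psi$ is finite. This is a contradiction.
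\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cogrowth}]
Let $g_S(z)=\int(z-x)^{-1}d\mu_{[S]}(x)$. For large $|z|$ this is $z^{-1}C(1/z)$. If $C$ satisfied an algebraic differential equation, then so would $g_S$, throughout the connected set $\C\setminus\sigma([S])$. The proof of Theorem~\ref{thm:simple} gives
\[
\kappa^4g_S(\kappa^4z)=\theta g(z)+g_1(z),
\]
where $g_1$ is holomorphic for $|z|<N/\kappa^4$. Since $N\ge|S_0|\ge2\kappa^6$, this disc contains $V$, and $g_1\in\mathcal M$. Then $g$ would satisfy a nontrivial algebraic differential equation over $\mathcal M$, contrary to Proposition~\ref{prop:hyper}.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:machine}}\label{app}

In each row of the table, $\xi$ is the left side of the indicated rule in \eqref{eq:rules}. Each entry after $\rho\xi$ is obtained from the preceding one by applying \eqref{eq:rules} once.
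\[
\begin{array}{c|llll}
 &\rho\xi&U\rho\xi&U^2\rho\xi&U^3\rho\xi\\ \hline
\text{(a)}&(0\beta,F_1,s\alpha)&(0\beta,E_1,s\alpha)&(\beta,F_1,0s\alpha)&(s\alpha,F_1,1\beta)\\
\text{(b)}&(x\beta,F_1,s\alpha)&(x\beta,E_1,s\alpha)&(x\beta,F_2,s\alpha)&(x\beta,E_2,s\alpha)\\
\text{(c)}&(\beta,E_2,10\alpha)&(0\alpha,E_1,0\beta)&(\alpha,F_1,00\beta)&(0\beta,F_1,1\alpha)\\
\text{(d)}&(\beta,E_2,1x\alpha)&(x\alpha,E_1,0\beta)&(x\alpha,F_2,0\beta)&(\beta,F_1,2x\alpha)\\
\text{(e)}&(x\beta,E_2,2\alpha)&(\alpha,E_2,0x\beta)&(0\alpha,F_2,x\beta)&(0\alpha,E_2,x\beta)\\
\text{(f)}&(0\beta,E_2,2\alpha)&(\alpha,E_2,00\beta)&(0\alpha,F_2,0\beta)&(\beta,F_1,20\alpha)
\end{array}
\]
The last entry of each row is the image under $\rho$ of the right side of that rule. This proves $U^3\rho=\rho U$. The statement about types can be read from the first three columns.

By rules (b) and (e), $U\Omega_0$ is the set of all configurations of type $1$ outside $\Omega_0$. By rules (a) and (b), $U^{-1}\Omega_0$ is the set of all configurations of type $0$ outside $\Omega_0$. Finally $U^3\Omega_0=\rho U\Omega=\Omega_0$, so $U^{-1}\Omega_0=U^2\Omega_0$. Hence $\Omega_0$, $U\Omega_0$ and $U^2\Omega_0$ partition $\Omega$. \qed

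\end{document}
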